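\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\N{\mathbb N}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\g{\mathfrak g}\def\fp{\mathfrak p}\def\fm{\mathfrak m}
\def\bn{\mathbf n}\def\bm{\mathbf m}\def\e{\mathbf e}\def\Uq{\mathbf U_q}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cV{\mathcal V}
\def\ve{\varepsilon}\def\Zqh{\widehat{\Z[q]}}
\renewcommand\Re{\operatorname{Re}}\renewcommand\Im{\operatorname{Im}}
\newcommand\Frac{\operatorname{Frac}}

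\begin{document}

\title[Resurgence of unified quantum invariants]{Resurgence of the unified quantum invariants of integral homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Habiro and L\^e attached to a simple Lie algebra $\g$ and an integral homology sphere $M$ an invariant $J_M$ which contains the Witten-Reshetikhin-Turaev invariants at all roots of unity. Its expansion at $q=1$ is the Ohtsuki series, the perturbative series of Chern-Simons theory at the trivial connection. We prove that for every $\g$ and every $M$, the expansion of $J_M$ at every root of unity is resurgent and Borel summable. The singularities of its Borel transform lie in finitely many arithmetic progressions, and their real parts are given by volumes of elements of the Bloch group. The same holds for the Kashaev invariant of every knot. This proves the resurgence conjectured by Costin and Garoufalidis. The proof shows that these divergent series satisfy linear difference equations in the level, with convergent coefficients.
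\end{abstract}

\maketitle

\section{Introduction}

This paper proves that the quantum invariants of an integral homology $3$-sphere, expanded at a root of unity, are resurgent and Borel summable. There is no restriction on the homology sphere, on the simple Lie algebra, or on the root of unity.

\subsection{The unified invariant and its expansions}
Let $\g$ be a simple complex Lie algebra and $M$ an integral homology sphere. Habiro \cite{Ha} for $sl_2$, and Habiro and L\^e \cite{HL} in general, constructed an invariant
\[ J_M=J^\g_M\in\Zqh=\varprojlim_n\Z[q]/((q;q)_n) \]
whose values at roots of unity are the Witten-Reshetikhin-Turaev (WRT) invariants of $M$. Write $\e(t)=\exp(2\pi it)$. For $\theta\in\Q$, the expansion of $J_M$ at the root of unity $\e(\theta)$ is
\[ \Phi_{M,\theta}(x)=J_M\big|_{q=\e(\theta+1/x)}\in\C[[1/x]]. \]
For $\theta=0$ this is the Ohtsuki series \cite[Proposition 1.9]{HL}, and $x$ is the shifted level of Chern-Simons theory. Each of these series determines $J_M$.

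Elements of $\Zqh$ behave like analytic functions in an arithmetic sense. Over $\C$, however, the series $\Phi_{M,\theta}$ usually diverge, and one wants to know whether they define analytic functions at all.

\subsection{The Borel transform}
The {\em Borel transform} of $\Phi=\sum_l\Phi_lx^{-l}\in\C((1/x))$ is
\[ \widehat\Phi(\zeta)=\sum_{l\ge1}\Phi_l\,\frac{\zeta^{l-1}}{(l-1)!}. \]
Garoufalidis and L\^e \cite{GL2} proved that the Borel transform of the Ohtsuki series converges near $0$. This leaves the following questions.
\begin{itemize}
\item Is the series {\em resurgent}, that is, can $\widehat\Phi$ be continued along all paths which avoid a discrete set?
\item Is it {\em Borel summable}, that is, does the continuation have a Laplace transform?
\item Where are the singularities?
\end{itemize}

Resurgence was conjectured for all homology spheres and knots by Costin and Garoufalidis \cite{CG}. The singularities are expected to be complex Chern-Simons invariants \cite{Ga1,GMP}; see \cite{KS} for a general framework. For $sl_2$ and Seifert homology spheres the Borel transform is known in closed form \cite{LR,CG,AM}. For hyperbolic examples there are precise conjectures with strong numerical support \cite{GGMW,Wh,CDGG}. Fantini and Wheeler \cite{FW} proved summability of the series attached to the state integrals of the knots $4_1$ and $5_2$, which belong to non-trivial connections. We know of no earlier proof of resurgence for the Ohtsuki series of a hyperbolic homology sphere.

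\subsection{Main result and consequences}
Braces denote rings of convergent power series. Let $D(z)=\Im\operatorname{Li}_2(z)+\arg(1-z)\log|z|$ be the Bloch-Wigner function. It is continuous on $\mathbb P^1(\C)$ and vanishes at $0,1,\infty$. A {\em Bloch volume} is a finite sum $\sum n_jD(z_j)$, where $n_j\in\Q$, $z_j\in\C\setminus\{0,1\}$, and $\sum n_j\,z_j\wedge(1-z_j)=0$ in $\Q\otimes\bigwedge^2\C^\times$. The Bloch volumes form a countable set \cite{Bl}, which contains the volumes of all hyperbolic $3$-manifolds of finite volume.

\begin{theorem}\label{main}
For every $\g$, every integral homology sphere $M$ and every $\theta\in\Q$, the series $\Phi=\Phi_{M,\theta}$ has the following properties.
\begin{itemize}
\item[(a)] There are $b_0,\dots,b_k\in\C\{1/x\}$, with $b_0(\infty)b_k(\infty)\ne0$, such that
\[ \sum_{j=0}^kb_j(x)\,\Phi(x+j)=0. \]
\item[(b)] The series $\widehat\Phi$ converges near $0$. There is a finite set $\Omega\subset\C$ such that $\widehat\Phi$ continues analytically along every path which starts near $0$ and avoids $\Omega+2\pi i\Z$.
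\item[(c)] The function $\widehat\Phi$ grows at most exponentially in every closed sector with vertex $0$ which, apart from its vertex, meets neither $i\R$ nor $\Omega+2\pi i\Z$.
\item[(d)] The set $\Omega$ can be chosen so that $2\pi\Re\omega$ is a Bloch volume for every $\omega\in\Omega$.
\end{itemize}
\end{theorem}

Theorem \ref{main} follows from Proposition \ref{JM} and the next theorem, which concerns the $q$-hypergeometric multisums defined in Section \ref{multisums}. We put $q^a=\e(a(\theta+1/x))$ for $a\in\Q$, and $|\bn|=\sum n_i$ for $\bn\in\N^s$.

\begin{theorem}\label{general}
Let $c(\bn)$, $\bn\in\N^s$, be a multisum and let $\theta\in\Q$. Suppose that the order of $c(\bn)$ in $1/x$ is at least $\epsilon|\bn|-C$, for some constants $\epsilon>0$ and $C$. Then $\Phi=\sum_\bn c(\bn)\in\C((1/x))$ has properties {\rm(a)--(d)}.
\end{theorem}

The individual terms of $c(\bn)$ need not be small. This matters, since the sum which defines $J_M$ converges only after cancellation.

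\subsubsection{Analytic functions of the level}
The following is immediate from (b), (c) and Watson's lemma.

\begin{corollary}
Write $\Phi=\Phi_{M,\theta}$. For all directions $\vartheta$ outside a countable set which can accumulate only at $\pm\pi/2$, the expression
\[ \Phi_0+\int_0^{e^{i\vartheta}\infty}e^{-x\zeta}\,\widehat\Phi(\zeta)\,d\zeta \]
defines a holomorphic function on a half-plane $\Re(e^{i\vartheta}x)>C$, with asymptotic expansion $\Phi$. In particular, each of these functions determines all the $\g$ WRT invariants of $M$.
\end{corollary}

\subsubsection{The Le-Murakami-Ohtsuki invariant}
The weight system of $\g$ takes the LMO invariant to the Ohtsuki series \cite{KLO}. This gives the following.

\begin{corollary}
The image of the LMO invariant of an integral homology sphere under the weight system of any simple Lie algebra is resurgent and Borel summable.
\end{corollary}

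\subsubsection{The Kashaev invariant}
The Kashaev invariants of a knot $K\subset S^3$ are the values of a single element $\langle K\rangle\in\Zqh$, see \cite{HuL} and \cite[Section 7.1]{Ha}. Proposition \ref{JM} covers this element too.

\begin{corollary}
For every knot $K$, the expansion of $\langle K\rangle$ at every root of unity has properties {\rm(a)--(d)}.
\end{corollary}

\begin{remark}
Part (d) is the real part of the relation between singularities and the Bloch group proposed in \cite{Ga2}. We do not prove that the singular points come from flat connections on $M$, and we do not determine the local form of the singularities. For toroidal manifolds, growth rates of quantum invariants need not be volumes of representations \cite{KMW}, so the first statement may need some care.
\end{remark}

\subsection{Outline of the proof}
\subsubsection{First step: changing the level}
Let $S(n)$ be the $n$-th partial sum of $\Phi$. It is a finite sum of products of $q$-factorials. The ratio of the $q$-factorials at two consecutive levels $x$ and $x+1$ is a value of Faddeev's quantum dilogarithm with parameter $b^2=1+1/x$. This function is holomorphic at $b=1$, that is, at $x=\infty$. We use it to identify the $q$-de Rham cohomology groups of the sum at the two levels. It follows that the shifts of $S(n)$ in the level are linearly dependent over convergent power series in $1/x$ and $n/x$.

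\subsubsection{Second step: passing to the limit}
Letting $n\to\infty$ gives a difference equation for $\Phi$. A generic deformation of the sum controls the extreme coefficients and the characteristic roots of this equation. In the Borel plane it becomes a Volterra equation with an entire kernel.

That Faddeev's function relates different values of $q$ through an analytic cocycle is an idea of Garoufalidis, Kashaev, Wheeler and Zagier \cite{GK,GZ,GW}, who use state integrals. We use sheaf cohomology instead, so no convergence of integrals is needed. Finiteness of $q$-de Rham cohomology goes back to Aomoto and Sabbah \cite{Ao,Sa}, and the description of quantum invariants by multisums to \cite{GL1}. The final step in the Borel plane is classical, see \cite{MS}.

\subsection{Organization of the paper}
Section \ref{s2} writes $J_M$ as a sum of multisums. Section \ref{s3} compares consecutive levels. Section \ref{s4} constructs a lattice which is stable under the change of level. Section \ref{s5} proves (a)--(c), and Section \ref{s6} proves (d).

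\section{Multisums}\label{s2}

In this section we reduce Theorem \ref{main} to Theorem \ref{general}. We then put the partial sums of a multisum into a normal form.

\subsection{Definitions}\label{multisums}
Put $(a;q)_n=\prod_{i=0}^{n-1}(1-aq^i)$ for $n\ge0$, and $1/(a;q)_n=\prod_{i=1}^{-n}(1-aq^{-i})$ for $n<0$.

A {\em domain} is a subset $P\subset\N^s\times\Z^{s'}$, given by finitely many affine inequalities with integer coefficients, whose fibers over $\N^s$ are finite. A {\em term} on $P$ is a function
\[ f=C\,(-1)^L\,q^{Q}\prod_j(q^{d_j};q^{d_j})_{A_j}^{\ve_j}. \]
Here $C$ is a fixed rational function of a fractional power of $q$, and $Q$ is a polynomial of degree at most two with rational coefficients. The functions $L$ and $A_j$ are affine with integer coefficients, and $A_j\ge0$ on $P$. The product is finite, the $d_j$ are positive integers, and $\ve_j=\pm1$. A {\em multisum} is a finite sum of functions of the form $\bn\mapsto\sum_{k:(\bn,k)\in P}f(\bn,k)$.

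\subsection{Multisum families in the quantum group}
In this subsection and the next we use the notation of \cite{HL}. Thus $\Uq$ is the quantum group of $\g$, with $v=q^{1/2}$, braid operators $T_i$ and bar involution $\iota_{\rm bar}$. The quasi-$R$-matrix and its inverse are $\sum F_\bm\otimes E_\bm$ and $\sum F'_\bm\otimes E'_\bm$. The twist forms are $\cT_\pm=\langle\mathbf r^{\pm1},\cdot\,\rangle$. We adjoin the fractional powers of $q$ to the ground field.

A {\em word} on a domain $P$ is a product of a fixed sequence of factors $E_i^{(A)}$, $F_i^{(A)}$, $K_\gamma$, in which the exponents $A\ge0$ and the elements $\gamma$ of the root lattice are affine functions on $P$. The weight of a word is an affine function on $P$. A {\em multisum family} in $\Uq^{\otimes m}$ is a finite sum of functions
\[ \bn\mapsto\sum_{k:(\bn,k)\in P}f(\bn,k)\,w_1(\bn,k)\otimes\dots\otimes w_m(\bn,k), \]
where $f$ is a term and the $w_i$ are words. For $m=0$ this is a multisum.

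\begin{lemma}\label{families}
{\rm(i)} Multisum families are preserved by tensor products, by permuting or multiplying tensor factors, and by applying $\Delta$, $S^{\pm1}$ or $T_i$ to one factor. They are also preserved by inserting $q^B$ or $K_\gamma$, where $B$ is quadratic and $\gamma$ is linear in $\bn$ and the weights of the words.

{\rm(ii)} The functions $\bm\mapsto E_\bm,F_\bm,E'_\bm,F'_\bm$ are multisum families.

{\rm(iii)} Multisum families are preserved by applying $\cT_\pm$ to one factor.
\end{lemma}

\begin{proof}
(i) The element $\Delta(E_i^{(a)})$ is a sum over $0\le j\le a$ of terms times $E_i^{(a-j)}K_i^j\otimes E_i^{(j)}$. Each of $S^{\pm1}(E_i^{(a)})$ and $T_i(E_i^{(a)})$ is a term times a word. For $j\ne i$, the element $T_i(E_j^{(a)})$ is a sum of terms times $E_i^{(r')}E_j^{(a)}E_i^{(r)}$, over $r+r'=-a\,a_{ij}$, where $(a_{ij})$ is the Cartan matrix \cite[37.1.3]{Lu}. The same holds for $F$. The other assertions are clear.

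(ii) Up to terms, $E_\bm$ and $F_\bm$ are products of images of divided powers of generators under fixed braids \cite[Sections 3.6, 3.7]{HL}. The primed elements are their images under $\iota_{\rm bar}$, which preserves terms and words.

(iii) First we reorder a word. The formula of \cite[3.1.9]{Lu}, with its Cartan factor expanded by the $q$-binomial theorem, writes $E_i^{(a)}F_i^{(b)}$ as a double sum of terms times words $F_i^{(b-t)}K_\gamma E_i^{(a-t)}$. After a fixed number of such steps every word has the form $w_-K_\gamma w_+$, where $w_-$ contains only $F$'s and $w_+$ only $E$'s. By applying the counit to the superfluous parts, we may assume that the families in (ii) involve only $E$'s or only $F$'s.

Let $(\,,)$ be the pairing of the two Borel parts \cite[6.12]{Ja}, for which $\{F_\bm\}$ and $\{E_\bm\}$ are dual bases. The formulas for $\mathbf r^{\pm1}$ and for the quantum Killing form \cite[Sections 3.7, 4.6--4.8]{HL} give
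\[ \cT_+(w_-K_\gamma w_+)=q^{B_+}\sum_\bm(F_\bm,w_+)(w_-,E_\bm),\qquad
\cT_-(w_-K_\gamma w_+)=q^{B_-}\sum_\bm(F'_\bm,w_+)(w_-,E'_\bm). \]
Here $B_\pm$ are quadratic in $\gamma$ and the weight of $w_+$, and the sums run over the finitely many $\bm$ of this weight.

It remains to see that the pairing of an $F$-word with an $E$-word is a multisum. Since products are dual to coproducts, (i) reduces this to the case where the $F$-word is a single factor $F_i^{(a)}$. The pairing then vanishes unless all $E_j$ with $j\ne i$ have exponent $0$. The remaining factors multiply to a term times $K_\gamma E_i^{(a')}$. Finally $(F_i^{(a)},E_i^{(a')})$ is zero for $a\ne a'$, and is a term for $a=a'$.
\end{proof}

\subsection{The unified invariant as a sum}
Put $o(\bn)=(q;q)_{\lfloor\max(\bn)/2\rfloor}$.

\begin{proposition}\label{JM}
There is a multisum $c$, with $c(\bn)\in o(\bn)\Z[v^{\pm1}]$, such that $J_M=\sum_\bn c(\bn)$. The same holds for $\langle K\rangle$.
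\end{proposition}

\begin{proof}
Let $\cK_m\subset\Uq^{\otimes m}$ be the integral module of \cite[Section 7.1]{HL}. It is shown there that $\cT_{\pm}\otimes\dots\otimes\cT_{\pm}$ maps $\cK_m$ to $\Z[q^{\pm1}]$, for all choices of signs. Let $\cC_m$ be the set of all sums $\sum_\bn X(\bn)$, where $X$ is a multisum family with $X(\bn)\in o(\bn)\cK_m$. These sets contain the units and are closed under tensor products.

In \cite[Sections 7.7--7.10]{HL} the multiplication, the braiding and its inverse, the braided coproduct and the braided antipode are written as sums $\sum_\bm f_\bm$. Each $f_\bm$, tensored with identity maps, sends the modules $\cK$ into $o(\bm)\cK$, see \cite[Section 7.6]{HL}. Each $f_\bm$ is given by a fixed formula built from the operations and elements of Lemma \ref{families}(i),(ii). Hence these maps preserve the sets $\cC_m$.

In \cite[Section 7.11]{HL} the invariant of the Borromean tangle is written as $\sum\mathbf b_{\bn,\bm}$. For $\max(\bm)\ge\max(\bn)$ we use the formula
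\[ \mathbf b_{\bn,\bm}=f^\mu f^{\rm ad}_\bm f^{\underline S}f^{\underline\Delta}\big(\Gamma_1(\bn)\otimes\Gamma_2(\bn)\big). \]
The argument is a multisum family in $\cK_2$. The maps $f^\mu,f^{\underline S},f^{\underline\Delta}$ have decompositions of the kind just described. The map $f^{\rm ad}_\bm$ is given by a formula of the same kind, and sends $\cK_3$ into $o(\bm)\cK_4$. For $\max(\bm)<\max(\bn)$ we use the companion formula in which $\bn$ and $\bm$ exchange roles. Thus the Borromean element lies in $\cC_3$.

By \cite[Proposition 2.14]{HL}, the universal invariant $J_T$ of every $m$-component bottom tangle with zero linking matrix lies in $\cC_m$. Since $J_M$ is obtained from such a $J_T$ by applying twist forms, Lemma \ref{families}(iii) gives the first assertion.

For $sl_2$ and a bottom knot $T$ with closure $K$, the element $\langle K\rangle$ is the eigenvalue of $J_T$ on the Verma module of highest weight $-\rho$ \cite[Section 7.1]{Ha}. It is obtained by applying the functional $w_-K_\gamma w_+\mapsto\boldsymbol\epsilon(w_-)\boldsymbol\epsilon(w_+)v^{-(\rho,\gamma)}$. This functional takes multisum families to multisums, and it maps Lusztig's integral form, which contains $\cK_1$, to $\Z[v^{\pm1}]$.
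\end{proof}

The order of $o(\bn)$ at any root of unity grows linearly in $|\bn|$. So Theorem \ref{general} implies Theorem \ref{main}. From now on we fix $c$, $\theta$ and $\Phi$ as in Theorem \ref{general}.

\subsection{Normal form of the partial sums}
Let $S(n)=\sum_{|\bn|\le n}c(\bn)$. Then $S(n)\to\Phi$ in $\C((1/x))$.

\begin{lemma}\label{normal}
There is an integer $N>0$, with $N\theta\in\Z$, such that the following holds. Put $\hbar=N/x$ and $p=q^N=\e(\hbar)$. Then $S(n)$ is a finite sum of sequences
\begin{equation}\label{piece}
C\sum_{k\in\N^d,\ \nu(k)\le n-n_0}p^{Q(k)+\kappa\cdot k}\prod_j(pa_j;p)_{A_j(k)}^{\ve_j}.
\end{equation}
Here $C$ is a non-zero element of $\C\{\hbar\}[1/\hbar]$, $Q$ is a quadratic form with integer coefficients, and $\kappa\in\Z^d$. The linear form $\nu$ has positive integer coefficients, and the $A_j$ are non-zero linear forms with coefficients in $\N$. Each $pa_j$ is a positive integer power of $q$.
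\end{lemma}

\begin{proof}
A domain is a finite disjoint union of sets $v_0+\N v_1+\dots+\N v_d$, with $v_1,\dots,v_d$ linearly independent \cite{ES}. Use the coefficients $k\in\N^d$ as coordinates on such a set. Since the fibers are finite, $|\bn|=n_0+\nu(k)$, where $\nu$ has positive coefficients. Since $A_j\ge0$, its coefficients are non-negative.

Let $N$ be a common multiple of all the $d_j$ and the denominator of $\theta$. Split $\N^d$ into residue classes modulo a sufficiently divisible integer. On each class the sign is constant, the non-constant coefficients of $Q$ lie in $N\Z$, and those of $A_j$ lie in $(N/d_j)\Z$. Now use the identity
\[ (q^{d_j};q^{d_j})_{A+(N/d_j)B}=(q^{d_j};q^{d_j})_A\prod_{i=1}^{N/d_j}(q^{d_j(A+i)};p)_B.\qedhere \]
\end{proof}

We call the sequences \eqref{piece} the {\em pieces} of $S$.

\begin{lemma}\label{gevrey}
The series $\widehat\Phi$ converges near $0$.
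\end{lemma}

\begin{proof}
The coefficient of $\hbar^l$ in $\Phi$ equals that in $S(n)$, for some $n=O(l)$. The factors of the Pochhammer symbols in $S(n)$ have the form $1-q^i$ with $0<i=O(l)$. For a small fixed $\epsilon'>0$, they have no zero in $0<|\hbar|\le\epsilon'/l$. On the circle $|\hbar|=\epsilon'/l$ their moduli lie between $\epsilon''i/l$ and $3$, for some fixed $\epsilon''>0$.

Since $B!/l^B\ge e^{-l}$ for all $B$, each Pochhammer symbol and its inverse are $e^{O(l)}$ on this circle. So are the powers of $p$ and the number of summands. By Cauchy's inequality the coefficient is $l^le^{O(l)}$.
\end{proof}

\section{Comparison of consecutive levels}\label{s3}

In this section we attach a cohomology group to a hypergeometric term. We construct an isomorphism between the groups at two consecutive levels, and show that it preserves finite sums. The ground ring is
\[ \cO=\C\{\hbar,y,\lambda\}. \]
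Later $y$ will stand for $n\hbar$, and $\lambda$ will be a deformation parameter.

\subsection{The module of a term}
Fix a quadratic form $Q(v)=\frac12v\cdot Bv$ on $\Z^d$ with integer coefficients, where $B$ is symmetric. Fix also non-zero integral linear forms $A_j$ and signs $\ve_j$, for $j$ in a finite set $I$. A {\em parameter system} is a tuple
\[ \varpi=(h,\alpha,\eta)\in\cO\times\cO^I\times\cO^d,\qquad h\ne0,\quad h(0)=0,\quad \eta(0)=0,\quad\alpha_j(0)\in[0,1). \]
Put $p=\e(h)$, $a_j=\e(\alpha_j)$ and $z_i=\e(\eta_i)$. Let $u=(u_1,\dots,u_d)$ be variables, and put $Y_j=a_ju^{A_j}$. For $c\in\Z^I$ and $l\in\Z^d$ define the rational function
\[ m_{c,l}=u^l\prod_j(pY_j;p)_{c_j}^{\ve_j}. \]
Let $\cM=\cM(\varpi)$ be the $\cO$-span of the $m_{c,l}$. It is the increasing union of the free modules $\cO[u^{\pm1}]\,m_{c,0}$, as all $\ve_jc_j\to-\infty$. The group $\Z^d$ acts on $\cM$ by
\[ (\mathsf S_vm)(u)=r_v(u)\,m(p^vu),\qquad r_v(u)=p^{Q(v)}z^vu^{Bv}\prod_j(pY_j;p)_{A_j(v)}^{\ve_j}. \]
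Indeed, writing $Av=(A_j(v))_j$, we have
\begin{equation}\label{shift}
\mathsf S_vm_{c,l}=p^{Q(v)+l\cdot v}z^v\,m_{c+Av,\,l+Bv}.
\end{equation}
Define
\[ \cH(\varpi)=\cM\Big/\sum_v(\mathsf S_v-1)\cM=H^d(\Z^d;\cM). \]

The {\em next level} is $\varpi'=\varpi/(1+h)$, and we mark its objects with primes. Thus $1/h'=1/h+1$. Put
\[ b=\sqrt{1+h},\qquad\delta=b-b^{-1}. \]
Then $h=b\delta$ and $h'=\delta/b$. We regard elements of $\cM$ and $\cM'$ as meromorphic functions of $w\in\C^d$, through
\[ u_i=\e(bw_i),\qquad u_i'=\e(w_i/b). \]

\subsection{Functions of exponential growth}
Let $\cA$ be the sheaf on $\R^d$ whose germs at $t$ are the holomorphic functions on a set
\[ \{w:|\Re w-t|<\epsilon\}\times\{|(\hbar,y,\lambda)|<\epsilon\} \]
which are bounded there by $Ce^{C|\Im w|}$, for some $\epsilon$ and $C$. Since $b(0)=1$, the translations of $w$ by $bv$ and by $v/b$ act on $\cA$ and cover the translation of $\R^d$ by $v$. The sheaf $\cA\cM$ is invariant under translation by $b^{-1}\Z^d$. It therefore descends to the torus $\R^d/\Z^d$.

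\begin{lemma}\label{cousin}
The cohomology of the descended sheaf is $\cM$ in degree $0$, and vanishes in positive degrees. The same holds for $\cA\cM'$, the lattice $b\Z^d$ and $\cM'$.
\end{lemma}

\begin{proof}
Cohomology on a compact space commutes with increasing unions. So it suffices to show that the descent of $\cA$ has cohomology $\cO[u^{\pm1}]$, concentrated in degree $0$. We push forward along one circle at a time, and compute the direct images on the fibers. Let $w$ be the variable of the circle. The other variables are parameters, and the estimates below preserve exponential bounds in them.

A section over the circle is a holomorphic function of $u\in\C^\times$ with polynomial growth at $0$ and $\infty$. So it is a Laurent polynomial, and the direct image is a direct sum of copies of the sheaf in one variable fewer.

It remains to show that $H^1$ of the circle vanishes. By the Mayer-Vietoris sequence for a subdivision into short closed arcs, it suffices to show that every germ $g$ at a point $t$ is the difference of the two end values of a section over $[t,t+1]$. We may take $t=0$. Let $P(w)=\cos(\pi bw)^{2K}$, with $K$ so large that $g/P$ decays exponentially in a strip $|\Re w|\le\epsilon$. For $|s|\le\epsilon$ put
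\[ G(w)=P(w)\int_{s+i\R}\frac{g(\xi)}{P(\xi)}\,\frac{b\,d\xi}{1-\e(b(w-\xi))},\qquad s<\Re w<s+\Re b^{-1}. \]
By Cauchy's theorem these definitions agree for different $s$. The kernel is bounded when $w-\xi$ stays away from $b^{-1}\Z$, so $G$ has exponential growth. Thus $G$ is a section over $[0,1]$. The residue at $\xi=w$ gives $G(w+b^{-1})-G(w)=g(w)$.

For $\cM'$, replace $b$ by $b^{-1}$.
\end{proof}

\subsection{Faddeev's quantum dilogarithm}
Let $\sigma(w)$ be the function which for $\Im b^2>0$ is given by
\[ \sigma(w)=\frac{(p\,\e(bw);p)_\infty}{(p'\,\e(w/b);p')_\infty}. \]
It is Faddeev's quantum dilogarithm \cite{Fa} at the argument $i(w+\delta/2)$. We use the following facts, which follow from its integral representation and its inversion formula \cite[Appendix A]{AK}.

The function $\sigma$ is meromorphic in $(w,b)$ for $b$ near $1$. For each $\epsilon>0$ and $b$ close enough to $1$, both $\sigma$ and $1/\sigma$ are holomorphic on $|\Re w|<1-\epsilon$, and are bounded there by $Ce^{C|\Im w|}$ uniformly in $b$. For $k,k'\in\Z$,
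\begin{equation}\label{faddeev}
\sigma(w+kb-k'/b)=\sigma(w)\,\frac{(p'\,\e(w/b);p')_{k'}}{(p\,\e(bw);p)_k}.
\end{equation}

Define
\[ F_0(w)=\e\big(-Q(w)-\eta\cdot w/b\big)\prod_j\sigma\big(A_j(w)+\alpha_j/b\big)^{\ve_j},\qquad F(w)=F_0(w)/F_0(0). \]
Here $F_0(0)$ is a unit of $\cO$, because $\alpha_j(0)\in[0,1)$. We have $p=\e(b^2)$ and $p'=\e(-b^{-2})$. So \eqref{faddeev} gives, for $v\in\Z^d$,
\begin{equation}\label{F}
F(w+bv)=F(w)/r_v(u),\qquad F(w-v/b)=F(w)\,r'_v(u').
\end{equation}

\begin{lemma}\label{equal}
One has $F\cdot\cA\cM'=\cA\cM$.
\end{lemma}

\begin{proof}
By \eqref{faddeev},
\begin{equation}\label{gen}
F_0\,m'_{c',0}=\e\big(-Q(w)-\eta\cdot w/b\big)\prod_j\sigma\big(A_j(w)+\alpha_j/b+c_jb-c_j'/b\big)^{\ve_j}\cdot m_{c,0}.
\end{equation}
Given $t\in\R^d$, fix $c-c'$ so that $A_j(t)+\alpha_j(0)+c_j-c_j'\in(-1,1)$ for all $j$. Then each $\sigma$-factor is a unit of the stalk $\cA_t$. So is the first factor, because $Q$ is real. Hence $F\cA_tm'_{c',0}=\cA_tm_{c,0}$. Now let all $\ve_jc_j\to-\infty$.
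\end{proof}

\subsection{The comparison isomorphism}
The formula $(\mathsf S_vg)(w)=r_v(u)g(w+\delta v)$ extends $\mathsf S_v$ to $\cA\cM$. Since $\delta(0)=0$, it acts on each stalk.

\begin{proposition}\label{W}
There is an $\cO$-linear isomorphism $W\colon\cH(\varpi')\to\cH(\varpi)$ with the following property. If $W[m']=[m]$, then for every $t\in\R^d$
\begin{equation}\label{local}
m-Fm'\in\sum_v(\mathsf S_v-1)(\cA\cM)_t.
\end{equation}
\end{proposition}

\begin{proof}
Let $G=\Z^d\times\Z^d$ act on the two sheaves through commuting operators $U_v$ and $V_v$:
\begin{align*}
\text{on }\cA\cM:&& U_vg&=g(w-v/b),& V_vg&=r_v(u)\,g(w+bv),\\
\text{on }\cA\cM':&& U_vg&=r'_v(u')\,g(w-v/b),& V_vg&=g(w+bv).
\end{align*}
These cover the translations of $\R^d$ by $\mp v$. On both sheaves $U_vV_v=\mathsf S_v$. The subgroup $G_0=\{U_vV_v\}$ acts trivially on $\R^d$. By \eqref{F} and Lemma \ref{equal}, multiplication by $F$ is an isomorphism of $G$-equivariant sheaves. It identifies their equivariant cohomology groups \cite[Chapter V]{Gr}.

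The subgroup $G_1=\{U_v\}$ acts freely and properly on $\R^d$, and $G/G_1\cong G_0$. By Lemma \ref{cousin}, the Hochschild-Serre spectral sequence for $G_1$ collapses. Its edge map is an isomorphism
\[ \cH(\varpi)=H^d(G/G_1;\cM)\longrightarrow H^d_G(\R^d;\cA\cM). \]
In the same way the subgroup $\{V_v\}$ gives $\cH(\varpi')\cong H^d_G(\R^d;\cA\cM')$. This defines $W$.

Now restrict to the group $G_0$ and the point $t$. By naturality, the composite of the edge map with this restriction is the map $H^d(G_0;\cM)\to H^d(G_0;(\cA\cM)_t)$ induced by inclusion. The same holds for $\cM'$. Since $H^d(\Z^d;\cdot\,)$ is the functor of coinvariants, \eqref{local} follows.
\end{proof}

\subsection{Finite sums}\label{finite}
Let $\cS$ be the ring of sequences $(s_n)$ in $\Frac\C\{\hbar,\lambda\}$, where two sequences are identified if they agree for large $n$. It is an $\cO$-algebra through the substitution $y=n\hbar$. A non-zero element of $\cO$ is divisible by only finitely many of the $y-n\hbar$. So $\cS$ is an algebra over $\Frac\cO$.

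We call $\varpi$ {\em terminating} if $I$ contains $d+1$ {\em special} indices $0,1,\dots,d$, all with sign $-1$, such that:
\begin{itemize}
\item $A_i(k)=k_i$ and $\alpha_i=0$ for $1\le i\le d$;
\item $A_0=-\nu$, where $\nu$ has positive coefficients, and $\alpha_0=(n-n_0)h$ when $y=n\hbar$;
\item $h/\hbar$ is a unit, and $\partial_\lambda\alpha_j(0)\ne0$ for every $j$ which is not special.
\end{itemize}
If $\varpi$ is terminating, so is $\varpi'$.

Let $\varpi$ be terminating and put $y=n\hbar$, with $n\ge n_0$. For $k\in\Z^d$ define
\[ f_c(k)=p^{Q(k)}z^k\prod_j(pa_j;p)^{\ve_j}_{A_j(k)+c_j}\in\Frac\C\{\hbar,\lambda\}. \]
The special factors make $f_c(k)$ vanish unless all $k_i\ge-c_i$ and $\nu(k)\le n-n_0+c_0$. So $f_c$ has finite support. For $g\in\cA_0$ put
\[ \Sigma(g\,m_{c,0})=\Big(\sum_{k\in\Z^d}g(\delta k)f_c(k)\Big)_n\in\cS. \]
At $w=\delta k$ we have $u=p^k$. Hence this definition is compatible with the inclusions between the modules $\cA_0m_{c,0}$, and it defines an $\cO$-linear map $\Sigma\colon(\cA\cM)_0\to\cS$. The operator $\mathsf S_v$ replaces $k$ by $k+v$ in the summand, so $\Sigma\circ\mathsf S_v=\Sigma$. In particular, $\Sigma$ is defined on $\cH(\varpi)$.

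\begin{lemma}\label{sums}
If $\varpi$ is terminating, then $\Sigma\circ W=\Sigma'$.
\end{lemma}

\begin{proof}
By \eqref{local} at $t=0$, it suffices to show that $\Sigma(Fm')=\Sigma'(m')$ for $m'=m'_{c,l}$. Use \eqref{gen} with $c'=c$. At $w=\delta k$, the coefficient of $m_{c,0}$ in $Fm'$ is
\[ p'^{\,l\cdot k}\,\e\big(-\delta^2Q(k)-\delta\,\eta\cdot k/b\big)\prod_j\left(\frac{\sigma(\alpha_j/b+(A_j(k)+c_j)\delta)}{\sigma(\alpha_j/b)}\right)^{\ve_j}. \]
We have $h-\delta^2=h'$ and $\eta-\delta\eta/b=\eta'$. So by \eqref{faddeev}, the product of this coefficient with $f_c(k)$ is $p'^{\,l\cdot k}f'_c(k)$. This is the summand of $\Sigma'(m')$.
\end{proof}

\section{A lattice stable under the change of level}\label{s4}

In this section we deform each piece of $S$ to a terminating parameter system. We then find a finitely generated module on which the change of level acts bijectively.

\subsection{Deformation of a piece}
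Consider a piece \eqref{piece} with $d>0$. Write $a_j=\e(\alpha_j^0+\rho_j\hbar)$, with $\alpha_j^0\in[0,1)\cap\frac1N\Z$ and $\rho_j\in\Q$. Take $h=\hbar$ and $\eta=\kappa\hbar$.

Adjoin the $d+1$ special factors, with $\alpha_0=y-n_0\hbar$. For each of them adjoin also a compensating factor, with the same $A_j$ and $\alpha_j$ but with sign $+1$. All the new factors have $\alpha_j^0=0$. Finally, add a multiple of $\lambda$ to each $\eta_i$ and to each $\alpha_j$ which is not special. We choose the coefficients of these multiples linearly independent over $\Q$.

The result is a terminating system $\varpi$. Write $\cH=\cH(\varpi)$. The sum $\Sigma[1]$ runs over the same $k$ as \eqref{piece}. Each summand is regular along $\lambda=0$, and there the new factors cancel in pairs. Therefore
\begin{equation}\label{special}
C\,\Sigma[1]\big|_{\lambda=0}\ \text{ is the piece \eqref{piece}.}
\end{equation}

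Let $\varphi$ be the substitution
\[ (\hbar,y,\lambda)\mapsto(\hbar,y,\lambda)/(1+N\hbar). \]
It acts compatibly on $\cO$ and on $\cS$. On functions of $x$ it is the shift $x\mapsto x+N^2$.

\begin{proposition}\label{Psi}
There is a $\varphi$-semilinear bijection $\Psi\colon\cH\to\cH$ such that $\Sigma\circ\Psi=\varphi\circ\Sigma$.
\end{proposition}

\begin{proof}
Applying $\varphi$ to the coefficients gives a semilinear bijection $\cH(\varpi)\to\cH(\varphi\varpi)$, compatible with the sums.

Passing $N$ times to the next level takes $\varpi$ to $\varpi^{(N)}=\varpi/(1+N\hbar)$. The system $\varphi\varpi$ is obtained from $\varpi^{(N)}$ by replacing $\alpha_j$ by $\alpha_j+n_jh$, where $n_j=N\alpha_j^0\in\N$. In the notation of $\varpi^{(N)}$, consider multiplication by
\begin{equation}\label{contig}
\prod_j\big((pY_j;p)_{n_j}/(pa_j;p)_{n_j}\big)^{\ve_j}.
\end{equation}
The denominators are units of $\cO$, since $a_j(0)\ne1$ when $n_j\ne0$. So this is an isomorphism $\cM(\varphi\varpi)\to\cM(\varpi^{(N)})$. It commutes with the $\mathsf S_v$ and preserves $\Sigma$.

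Now return to $\cH(\varpi)$ by applying Proposition \ref{W} and Lemma \ref{sums}, $N$ times.
\end{proof}

For a piece with $d=0$ we simply take $\cH=\cO$, $\Psi=\varphi$ and $\Sigma[1]=1$.

\subsection{Finiteness}
Call a non-zero pair $(\mu,t)\in\Z^I\times\Z^d$ {\em balanced} if $\sum_j\mu_jA_j+Bt=0$.

\begin{lemma}\label{fg}
There are a finite set $E\subset\cH$ and finitely many balanced pairs $(\mu,t)$ with the following property. Let $\cO'$ be an $\cO$-algebra, and consider the elements
\begin{equation}\label{res}
1\pm p^ia^\mu z^t,\qquad i\in\Z.
\end{equation}
If they are all units of $\cO'$, then $E$ generates $\cH\otimes\cO'$. If they are units for all large $|i|$, then $\cH\otimes\cO'$ is finitely generated.
\end{lemma}

\begin{proof}
For $\gamma=(c,l)$, let $[\gamma]\in\cH$ be the class of $m_{c,l}$. By \eqref{shift}, up to a unit $[\gamma]$ depends only on the image of $\gamma$ in
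\[ \Gamma=(\Z^I\times\Z^d)/\{(Av,Bv):v\in\Z^d\}. \]
This group is free, because the $k_i$ are among the forms $A_j$. Fix a Euclidean norm on $\Gamma\otimes\R$. Let $\xi_j=(\ve_je_j,0)$, where $e_j$ is the $j$-th basis vector, and let $\beta_j=(0,A_j)$. The recursion of the Pochhammer symbol gives
\begin{equation}\label{three}
[\gamma]=[\gamma+\xi_j]+p^{c_j+(1+\ve_j)/2}a_j\,[\gamma+\beta_j].
\end{equation}

Let $\ell$ be a non-zero real linear form on $\Gamma$. By {\em lower terms} we mean an $\cO$-linear combination of classes $[\gamma+\gamma']$, where $\ell(\gamma')<0$ and $\gamma'$ lies in a finite set depending only on $\ell$.

Suppose first that, for some $j$, the maximum of $0,\ell(\xi_j),\ell(\beta_j)$ is attained only once. Then a translate of \eqref{three} writes every $[\gamma]$ as lower terms.

Otherwise, each $j$ is of one of the four types
\[ \ell(\xi_j)=0>\ell(\beta_j),\qquad\ell(\beta_j)=0>\ell(\xi_j),\qquad\ell(\xi_j)=\ell(\beta_j)>0,\qquad\ell(\xi_j)=\ell(\beta_j)=0. \]
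For the first three types, \eqref{three} lets us move $\gamma$ by $\xi_j$, by $\beta_j$, or by $\beta_j-\xi_j$, respectively, modulo lower terms. The first move has multiplier $1$. The other two have multiplier $\pm p^{c_j+\rm const}a_j$. The inverse moves are allowed too.

The types define a relatively open rational cone of linear forms containing $\ell$. Choose in it an integral form $\ell_0(c,l)=\mu\cdot c+t\cdot l$ whose direction is close to that of $\ell$. The pair $(\mu,t)$ is balanced, because $\ell_0$ is defined on $\Gamma$. For every $j$, the vector
\[ \ve_j\big(\ell_0(\beta_j)\xi_j-\ell_0(\xi_j)\beta_j\big)=\big(A_j(t)e_j,\,-\mu_jA_j\big) \]
is an integer multiple of the allowed move, and it is zero for the fourth type. The sum of these vectors is $(At,Bt)$. Perform all these moves, and then return to $\gamma$ by \eqref{shift}. We obtain
\[ \big(1\pm p^{\,{\rm const}-\ell_0(\gamma)}a^{-\mu}z^{-t}\big)[\gamma]=\text{lower terms}. \]

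Identify $\ell$ with a vector by the Euclidean norm. Suppose that $\gamma$ is large and that its direction is close to that of $\ell$. Then, in both cases, all the lower terms have smaller norm than $\gamma$. In the second case, moreover, $\ell_0(\gamma)\to\infty$ with $\gamma$. Finitely many such neighborhoods of directions cover the sphere. Induction on the norm proves the lemma.
\end{proof}

\subsection{The lattice}
Let $\cR$ be the localization of $\cO$ at the prime ideal $(\hbar,\lambda)$. It is a regular local ring of dimension two, with maximal ideal $\fm$ and residue field $\Frac\C\{y\}$. The automorphism $\varphi$ acts trivially on each $\fm^i/\fm^{i+1}$. By Lemma \ref{fg}, the space $\cV=\cH\otimes\Frac\cO$ has finite dimension. The maps $\Psi$ and $\Sigma$ extend to it. For a prime $\fp$ of $\cR$, let $\cH_\fp$ be the image of $\cH\otimes\cR_\fp$ in $\cV$.

\begin{proposition}\label{lattice}
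There is a free $\cR$-module $\cL\subset\cV$ of finite rank such that $[1]\in\cL$, $\Psi\cL=\cL$ and $\cL_{(\hbar)}=\cH_{(\hbar)}$.
\end{proposition}

\begin{proof}
For a balanced pair, write $a^\mu z^t=\e(s_0+s_1\hbar+s_2y+s_3\lambda)$. We claim that
\begin{equation}\label{nonconstant}
(s_2,s_3)\ne(0,0).
\end{equation}
Indeed, if $s_3=0$, then linear independence shows that $t=0$ and that $\mu$ is supported on the special indices. Balancing then gives $\sum_{i\ge1}\mu_ik_i=\mu_0\nu(k)$. Hence $s_2=\mu_0\ne0$.

So each element \eqref{res} is either a unit of $\cR$, or a unit times $(i+s_1)\hbar+s_3\lambda$ with $s_3\ne0$. Call the primes $(\lambda-s\hbar)$, $s\in\C$, {\em resonant}. Each of them is fixed by $\varphi$, and contains the elements \eqref{res} for only finitely many $i$.

Let $L\subset\cV$ be the $\cR$-span of $E$ and $[1]$. By Lemma \ref{fg}, $\cH_\fp$ is finitely generated for every prime $\fp$ of height one. It equals $L_\fp$ if $\fp$ is not resonant. Also $\Psi\cH_\fp=\cH_{\varphi\fp}$.

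The two lattices $L$ and $\Psi L$ differ at a finite set $Z$ of primes of height one. By what we have just seen, all of these are resonant. Put
\[ \cL=\bigcap_{\fp\notin Z}L_\fp\ \cap\ \bigcap_{\fp\in Z}\cH_\fp, \]
where $\fp$ runs over the primes of height one. Then $\Psi\cL=\cL$ and $[1]\in\cL$. The module $\cL$ is finitely generated and reflexive, with the indicated localizations \cite[Chapter VII, \S4.3]{Bo}. A reflexive module over a regular local ring of dimension two is free.
\end{proof}

From now on $\cL$ denotes the direct sum of the modules $C\cL$ over all the pieces, where $C$ is the constant in \eqref{piece}. It is still stable under $\Psi^{\pm1}$, since $\varphi(C)/C\equiv1\pmod\hbar$. Let $\mathbf s\in\cL$ be the element with components $C[1]$, and let $\Sigma$ be the sum of the maps for the pieces. By \eqref{special},
\begin{equation}\label{Ss}
\Sigma(\mathbf s)\big|_{\lambda=0}=(S(n))_n.
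\end{equation}
The map $\Psi$ is linear on $\cL/\hbar\cL$. Let $\chi(X;y,\lambda)$ be its characteristic polynomial.

\section{The difference equation and the Borel transform}\label{s5}

In this section we prove parts (a)--(c) of Theorem \ref{general}.

\subsection{Passing to the limit}
An {\em equation} for $\Phi$ is a finite relation $\sum_jb_j\,\varphi^j\Phi=0$ with $b_j\in\C\{\hbar\}$. Its {\em symbol} is $\sum_jb_j(0)X^j$. The symbols form an ideal of $\C[X^{\pm1}]$.

\begin{lemma}\label{limit}
Suppose that $\sum_jg_j\Psi^j\mathbf s=0$, with $g_j\in\cO$. Then for every $i$, the coefficient of $y^i$ in $\sum_jg_j(\hbar,y,0)\,\varphi^j\Phi$ vanishes. So it is an equation for $\Phi$.
\end{lemma}

\begin{proof}
Apply $\Sigma$ and put $\lambda=0$. By Proposition \ref{Psi} and \eqref{Ss},
\[ \sum_jg_j(\hbar,n\hbar,0)\,\varphi^jS(n)=0\qquad\text{for all large }n. \]
Fix $l$. For large $n$, replacing $S(n)$ by $\Phi$ does not change the coefficient of $\hbar^l$. After this replacement the coefficient is a polynomial in $n$, so it vanishes identically. The substitution $y=n\hbar$, with $n$ an indeterminate, is injective on $\C[[\hbar,y]][1/\hbar]$.
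\end{proof}

\subsection{Proof of (a)}
The module $\cL$ is Noetherian. So for large $k$, the element $\Psi^k\mathbf s$ is an $\cR$-linear combination of $\mathbf s,\dots,\Psi^{k-1}\mathbf s$. The same argument for $\Psi^{-1}$ shows that $\mathbf s$ is a combination of $\Psi\mathbf s,\dots,\Psi^k\mathbf s$.

Apply $\Psi^{k+1}$ to the first relation, add the second, and clear denominators. We get a relation as in Lemma \ref{limit}, whose first and last coefficients are the same element $g\in\cO$, with $g(0,y,0)\ne0$. Take the coefficient of a power of $y$ which occurs in $g(0,y,0)$. Since $\varphi$ is the shift of $x$ by $N^2$, this proves (a). \qed

\subsection{The characteristic roots}
Let $\Xi$ be the set of $X_0\in\C^\times$ such that $\chi(X_0;y,0)=0$ identically in $y$. It is finite.

\begin{lemma}\label{symbol}
The series $\Phi$ has an equation whose symbol has no root in $\C^\times\setminus\Xi$.
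\end{lemma}

\begin{proof}
Lift $\chi(X;y,0)$ to $\tilde\chi\in\cR[X]$. By the Cayley-Hamilton theorem, $\tilde\chi(\Psi)\cL\subset\fm\cL$. Since $\varphi$ is trivial on $\fm^i/\fm^{i+1}$, it follows that $\tilde\chi(\Psi)^K\cL\subset\fm^K\cL$ for all $K$.

Let $\cN\subset\cL$ be the $\cR$-span of the $\Psi^j\mathbf s$, $j\in\Z$. By the Artin-Rees lemma, $\tilde\chi(\Psi)^K\mathbf s\in\fm\cN$ for large $K$. Clearing denominators gives a relation as in Lemma \ref{limit}, with
\[ \sum_jg_j(0,y,0)X^j=g(y)\,\chi(X;y,0)^K,\qquad g\ne0. \]
The coefficients of the powers of $y$ in this expression are symbols. Their common roots in $\C^\times$ are the elements of $\Xi$. Their greatest common divisor is also a symbol.
\end{proof}

Choose a finite set $\Omega$ such that
\begin{equation}\label{Omega}
\Omega+2\pi i\Z=\{\omega\in\C:e^{-N^2\omega}\in\Xi\}.
\end{equation}

\subsection{Proof of (b) and (c)}
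Multiplying $\Phi$ by $x^{-K}$ does not change the symbols. The old Borel transform is the $K$-th derivative of the new one, and the sectors in (c) can be slightly enlarged. So we may assume that $\Phi\in x^{-1}\C[[1/x]]$.

Consider an equation $\sum_{j=0}^kb_j(x)\Phi(x+j)=0$, and put $P(X)=\sum b_j(\infty)X^j$. The Borel transforms $\widehat b_j$ are entire functions of exponential type, because the $b_j$ converge. By Lemma \ref{gevrey}, near $\zeta=0$ we have
\begin{equation}\label{volterra}
P(e^{-\zeta})\,\widehat\Phi(\zeta)+\int_0^\zeta\Big(\sum_{j=0}^k\widehat b_j(\zeta-\xi)\,e^{-j\xi}\Big)\widehat\Phi(\xi)\,d\xi=0.
\end{equation}

First use the equation of Lemma \ref{symbol}. Fix a small $\zeta_0\notin\Omega+2\pi i\Z$. The part of the integral from $0$ to $\zeta_0$ is an entire function of $\zeta$. After division by $P(e^{-\zeta})$, \eqref{volterra} is a linear Volterra equation of the second kind based at $\zeta_0$. Its data are holomorphic outside $\Omega+2\pi i\Z$. Picard iteration converges locally uniformly on the universal cover of $\C\setminus(\Omega+2\pi i\Z)$. This proves (b).

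Next use the equation of (a), for which $P$ has degree $k$ and $P(0)\ne0$. In a closed sector which meets $i\R$ only at $0$, for large $|\zeta|$ we have
\[ |P(e^{-\zeta})|\ge\epsilon\max(1,|e^{-k\zeta}|)\ge\epsilon\,|e^{-j\xi}|\qquad(0\le j\le k,\ \xi\in[0,\zeta]). \]
So \eqref{volterra} gives $|\widehat\Phi(\zeta)|\le C\int_0^\zeta e^{C|\zeta-\xi|}|\widehat\Phi(\xi)|\,|d\xi|$ for large $|\zeta|$. Gronwall's inequality proves (c). \qed

\section{The real parts of the singularities}\label{s6}

In this section we prove (d). By \eqref{Omega}, it suffices to show that $2\pi\log|X_0|$ is a Bloch volume for every $X_0\in\Xi$. The polynomial $\chi$ is a product over the pieces, so we may consider one piece. A piece with $d=0$ contributes only $X_0=1$, and we assume that $d>0$.

\subsection{Critical points}
Put $\hbar=0$. Then $p=b=1$, the automorphism $\varphi$ is the identity, and all the parameter systems in the proof of Proposition \ref{Psi} coincide. The operator $\mathsf S_v$ is multiplication by $r_v$. So $\cH/\hbar\cH$ is the coordinate ring of the {\em critical scheme}
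\begin{equation}\label{crit}
z^vu^{Bv}\prod_j(1-Y_j)^{\ve_jA_j(v)}=1\quad(v\in\Z^d),\qquad Y_j\ne1.
\end{equation}
By Lemma \ref{fg} and \eqref{nonconstant}, this scheme is finite over the complement of a curve in the germ of the $(y,\lambda)$-plane.

Apply \eqref{local} to the finitely many generators $E$ and to $t\in[0,1]^d$. By compactness, the resulting congruences hold for all $(y,\lambda)$ in one neighborhood of $0$. They say that $W$ acts on the local ring of each critical point $u=\e(w)$ as multiplication by $F$. Taking \eqref{contig} into account, the eigenvalues of $\Psi$ on a general fiber are the numbers
\[ \Lambda(w)=F(w)^N\prod_{j:\,n_j\ne0}\Big(\frac{1-Y_j}{1-a_j}\Big)^{\ve_jn_j}. \]
Since $\cL_{(\hbar)}=\cH_{(\hbar)}$, a general fiber of $\cL/\hbar\cL$ is a quotient of that of $\cH/\hbar\cH$. Hence, for small $(y,\lambda)$ outside a curve, every root of $\chi(X;y,\lambda)$ is one of the $\Lambda(w)$.

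Now restrict to $\lambda=y^K$. For large $K$, this curve is not contained in the exceptional curve, and $\chi(X_0;y,y^K)\to0$ as $y\to0$. Since $\chi$ is monic, it has roots tending to $X_0$. The critical points over the curve form finitely many branches, given by convergent Puiseux series in $y$. On one of them, $\Lambda(w)\to X_0$ along a sequence $y\to0$. Fix this branch.

\subsection{The modulus of the eigenvalue}
For $b=1$ and $Y=\e(w)$ one has \cite{GK}
\[ \sigma(w)=\exp\Big(\frac i{2\pi}\big(\operatorname{Li}_2(Y)+2\pi iw\log(1-Y)\big)\Big). \]
Hence $\log|\sigma(w)|=-D(Y)/2\pi-\Re w\,\log|1-Y|$.

Take $\log|\cdot|$ in \eqref{crit}. The result is linear in $v$, so we may put $v=\Re w$. This gives
\[ \sum_j\ve_jA_j(\Re w)\log|1-Y_j|=2\pi\Im Q(w)+2\pi\Im\eta\cdot\Re w. \]
Substituting in the definition of $F_0$, we get
\[ \log|F_0(w)|=-\frac1{2\pi}\sum_j\ve_jD(Y_j)-\sum_j\ve_j\Re\alpha_j\,\log|1-Y_j|+2\pi\Re\eta\cdot\Im w. \]
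On our branch, $\Im w$ and $\log|1-Y_j|$ are $O(\log|y|)$, while $\eta$ and $\alpha_j-\alpha_j^0$ are $O(y)$. The terms $\alpha_j^0\log|1-Y_j|$ cancel against the second factor of $\Lambda$, since $n_j=N\alpha_j^0$. The corresponding terms of $F_0(0)$ cancel in the same way. Let $Z_j\in\mathbb P^1(\C)$ be the limit of $Y_j$. We conclude that
\begin{equation}\label{volume}
2\pi\log|X_0|=-N\sum_j\ve_j\big(D(Z_j)-D(\e(\alpha_j^0))\big).
\end{equation}

\subsection{Proof of (d)}
Each $\e(\alpha_j^0)$ is a root of unity, so $D(\e(\alpha_j^0))$ is a Bloch volume. Let $\mathbb F$ be the field of Puiseux series in $y$. By \eqref{crit} and the symmetry of $B$, in $\Q\otimes\bigwedge^2\mathbb F^\times$ we have
\[ \sum_j\ve_j\,Y_j\wedge(1-Y_j)=\sum_j\ve_j\,a_j\wedge(1-Y_j)-\sum_iu_i\wedge z_i. \]
Apply the homomorphism $\mathbb F^\times\to\C^\times$ which takes a series to its leading coefficient. The right hand side goes to zero, because the $a_j$ and $z_i$ go to roots of unity. The element $Y_j\wedge(1-Y_j)$ goes to zero if $Z_j\in\{0,1,\infty\}$, and to $Z_j\wedge(1-Z_j)$ otherwise. So \eqref{volume} is a Bloch volume. This completes the proofs of Theorems \ref{general} and \ref{main}. \qed

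\end{document}
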